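\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}
\newcommand{\BD}{\mathbb D}\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\CP}{{\mathbb C_p}}
\newcommand{\Qb}{{\breve{\mathbb Q}_p}}
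\newcommand{\Qa}{{\breve{\mathbb Q}_p^{\mathrm{alg}}}}
\newcommand{\ol}{\overline}\newcommand{\wh}{\widehat}
\newcommand{\an}{{\mathrm{an}}}\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\MT}{\mathrm{MT}}\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\per}{\mathrm{per}}\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Hecke orbits of subvarieties over $p$-adic fields]{Hecke orbits of subvarieties and almost intersections over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how well the fibers of one family of $g$-dimensional abelian varieties can be approximated $p$-adically by fibers that are isogenous to members of a second family. Over a discretely valued field of degree larger than $g(2g+1)$ over $\BQ_p$, we prove that the fibers lying in the Hecke orbit of a given subvariety of the Siegel moduli space are nowhere dense, unless all fibers lie in it. Nothing is assumed about $p$, the reduction type, or the dimensions of the families. We also bound the dimension of the closure of this set, and show that nowhere density can fail in degree at most $g(2g+1)$. A main step is a local theorem of Andr\'e--Pink type: a Hecke orbit that meets a subvariety meets it in a point of uniformly bounded ramification.
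\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nowhere density}
A Hecke orbit on a Shimura variety is dense for the complex topology. Its $p$-adic closure is expected to be much smaller. Qiu \cite[Conjecture 1.3.1, Theorem 1.3.2]{Qiu} studied this on ordinary Siegel formal moduli schemes, and related the approximation of a formal subscheme by Hecke orbits of points to linearity in Serre--Tate coordinates. Here we consider the Hecke orbit of a whole subvariety, and allow arbitrary reduction.

Fix a prime $p$ and an integer $N\geq 3$ prime to $p$. Let $S/\BQ_p$ be the moduli space of principally polarized abelian varieties of dimension $g$ with similitude level-$N$-structure, and let $A_x$ be the abelian variety at $x$. Subvarieties are reduced but may be reducible. For a closed subvariety $Z\subset S_\CP$, its Hecke orbit $\cH(Z)\subset S(\CP)$ is the set of $x$ that admit an isogeny $A_x\to A_z$, with $z\in Z(\CP)$, preserving the polarizations up to a scalar. Isogenies of degree divisible by $p$ are included. Let $\cH^+(Z)$ be the larger set obtained by allowing all isogenies. Both sets are countable unions of closed subvarieties of dimension at most $\dim Z$.

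The following folklore conjecture was recorded by Fu \cite{Fu1}, for all Shimura varieties of Hodge type.

\begin{conj}\label{conj}
If $\dim Z<\dim S$, then $\cH(Z)$ is nowhere dense in $S(\CP)$.
\end{conj}

In the presence of good reduction, the work of Maulik and Poonen \cite{MaP} treats points and subvarieties with extra endomorphisms. According to \cite{Fu2}, Engel and Shankar have a proof for Shimura subvarieties. Fu \cite{Fu2} proved the analogous statement for arbitrary subvarieties of projective unitary Shimura varieties that are uniformized by Drinfeld spaces. There, compactness keeps all periods within the translates of a quasi-compact set. This is not available on $S$.

We prove the analog of Conjecture \ref{conj} over all discretely valued fields of large degree. We do so in a relative form, where $S$ is replaced by the base of any family.

\begin{thm}\label{main}
Let $F\subset \CP$ be a closed subfield with discrete valuation, and $f:Y\to S_F$ a morphism from a smooth geometrically irreducible variety. Let $Z\subset S_\CP$ be a closed subvariety such that $f(Y(\CP))\not\subset\cH(Z)$. If
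$$g(2g+1)<[F:\BQ_p]\leq\infty,$$
then $Y(F)\cap f^{-1}\cH(Z)$ is nowhere dense in $Y(F)$.

The same holds for $\cH^+(Z)$, with $g(2g+1)$ replaced by $4g^2-1$.
\end{thm}

The bound on the degree does not depend on $p$, $Y$ or $Z$. The field $F$ may be unramified or totally ramified, and the fibers may have bad reduction. For instance, $Y$ may be a curve and $Z$ a hypersurface. One may also take for $Y$ a Shimura variety of Hodge type that maps finitely to $S$ by an embedding of Shimura data. Then the theorem shows that the Hecke orbit of a proper closed subvariety of $Y$ is nowhere dense in $Y(F)$.

We do not prove Conjecture \ref{conj} itself. The constants in our estimates depend on the ramification of $F$, so the method does not reach $F=\CP$.

\subsection{Dimension and the critical degree}
Let $m=m(Y,Z)$ be the largest dimension of a locally closed subvariety of $Y_\CP$ that $f$ maps into $\cH(Z)$. Put $m=0$ if there is none. Thus $m$ is the largest dimension of the preimage of a single Hecke translate of $Z$. Taking the closure of all the translates increases the $p$-adic dimension by a bounded amount only.

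\begin{thm}\label{dimthm}
Let $[F:\BQ_p]=n<\infty$, let $f:Y\to S_F$ be a morphism from a smooth geometrically irreducible variety, and let $Z\subset S_\CP$ be any closed subvariety. Then every compact part of the closure of $Y(F)\cap f^{-1}\cH(Z)$ in $Y(F)$ is covered by
$$O\big(p^{\,b\,(nm+g(2g+1))}\big)$$
balls of radius $p^{-b}$, as $b\to\infty$. In particular, the closure has measure zero if $n(\dim Y-m)>g(2g+1)$.

The same holds for $\cH^+(Z)$, with the corresponding $m$ and with $g(2g+1)$ replaced by $4g^2-1$.
\end{thm}

For example, suppose that $g\geq4$ and $n(g-2)(g-3)>8g^2-2$. Then outside a closed subset of $S(F)$ of measure zero, no $A_x$ is isogenous to a Jacobian. That such abelian varieties exist over $\ol\BQ$ is known from \cite{CO,Tsi,MZ}. The theorem shows that a congruence condition at one prime of large degree suffices to produce them.

The number $g(2g+1)=\dim \Sp_{2g}$ is the actual threshold, up to the parity of $n$.

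\begin{thm}\label{sharp}
Let $N=p+1$, and let $F$ be an extension of $\BQ_{p^2}$ with $[F:\BQ_p]\leq g(2g+1)$. Then there is a hypersurface $Z\subset S_F$ such that $S(F)\cap\cH(Z)$ is dense in a nonempty open subset of $S(F)$.
\end{thm}

\subsection{Bounded ramification}
Let $\Qb\subset\CP$ be the completed maximal unramified extension of $\BQ_p$, and $\Qa$ its algebraic closure in $\CP$. The points isogenous to a given one have unbounded ramification. In \cite{Qiu}, the highly ramified points are handled by a trick of Boxall and the toric action on an Igusa scheme. Neither tool is available for general reduction. We use the following theorem in their place.

\begin{thm}\label{descent}
Let $Z\subset S_\Qa$ be a closed subvariety. There is a constant $C_Z$ with the following property. Let $A$ be an abelian variety over a finite extension $F$ of $\Qb$, and assume that $A$ is isogenous over $\Qa$ to $A_z$ for some $z\in Z(\Qa)$. Then the Hecke orbit of $z$ contains a point $z'\in Z(\Qa)$ with $[F(z'):F]\leq C_Z$.
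\end{thm}

The constant is independent of $F$ and $A$, and there is no hypothesis on the size of the Galois image.

\subsection{Structure and strategy}
In Section \ref{secdescent}, we prove Theorem \ref{descent}. We follow the method of Pila and Zannier \cite{PZ}, which Orr \cite{Orr1} applied to the Andr\'e--Pink conjecture. Over a local field there is no isogeny estimate between $A$ and $A_z$. However, the conjugates of $z$ under inertia are related \emph{to each other} by isogenies whose degrees are polynomial in the number of conjugates. This is enough for point counting.

In Section \ref{secperiods}, we attach to a point the Hodge filtrations of $n$ of its conjugates, and use Frobenius to place them in one vector space. An isogeny then relates two such $n$-tuples by one element of $\GSp_{2g}$. Lawrence and Venkatesh \cite{LV} exploited a large local degree in a similar way, to make a Frobenius centralizer small compared with a flag variety. Tuples of conjugates of bounded ramification also appear in the work of Dogra and Saha \cite{DS} on abelian varieties. Our points $z$ lie in infinitely many residue discs, so we need the periods to vary overconvergently with the disc.

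In Section \ref{seccount}, we put all the isogenies in a compact part of one analytic space, whose dimension at these points is at most $nm+g(2g+1)$. An interpolation argument turns this into a count of residue classes, and Theorems \ref{main} and \ref{dimthm} follow.

Theorem \ref{sharp} is proved in Section \ref{secsharp}.

\section{Inertia and weakly special subvarieties}\label{secdescent}
In this section we fix an isomorphism of fields $\Qa\simeq\BC$. We write $I_F=\Gal(\Qa/F)$ for a finite extension $F/\Qb$. Let $(G,X)$ be the Siegel datum, with $G=\GSp_{2g}$, and let $K\subset G(\wh\BZ)$ be the principal congruence subgroup of level $N$. Let $\pi:X^+\to S(\BC)$ be the uniformization of the neutral component.

\subsection{Small subgroups}
\begin{defn}
Let $H$ be a linear algebraic group over $\BQ$. A compact subgroup $\Gamma\subset H(\BA_f)$ is \emph{small} if its projections $\Gamma_\ell\subset H(\BQ_\ell)$ satisfy the following conditions.
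\begin{itemize}
\item For $\ell\neq p$, the group $\Gamma_\ell$ is topologically generated by a unipotent element.
\item The eigenvalues of the elements of $\Gamma_p$ in a faithful representation (and thus in every representation) lie in $1+p^2\cO_\CP$.
\end{itemize}
\end{defn}

Homomorphisms of algebraic groups preserve smallness. If $\Gamma$ is small, then $\Gamma_\ell$ is a pro-$\ell$ group for every $\ell$, so that $\Gamma=\prod_\ell\Gamma_\ell$. Moreover, $\gamma=\exp(\log\gamma)$ for all $\gamma\in\Gamma_\ell$.

\begin{lem}\label{denom}
Let $\Gamma\subset\GL_d(\BA_f)$ be small, let $K'\subset\GL_d(\wh\BZ)$ be the principal congruence subgroup of level $p^2$, and let $i=[\Gamma:\Gamma\cap K']$. Then $d!\,i^d\,\Gamma\subset M_d(\wh\BZ)$.
\end{lem}
\begin{proof}
The $\ell$-part $i_\ell$ of $i$ equals $[\Gamma_\ell:\Gamma_\ell\cap K'_\ell]$. Let $\gamma\in\Gamma_\ell$. The orbit of the trivial coset under $\gamma$ has $\ell$-power size at most $i_\ell$. So $\kappa=\gamma^{i_\ell}$ lies in $K'_\ell$.

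If $\ell\neq p$, then $\gamma=\sum_{j<d}\binom{1/i_\ell}{j}(\kappa-1)^j$, which gives the bound at $\ell$.

If $\ell=p$, put $T=p^{-2}\log\gamma=p^{-2}i_p^{-1}\log\kappa\in i_p^{-1}M_d(\BZ_p)$. The eigenvalues of $T$ are integral. By the Cayley--Hamilton theorem, $\gamma=\sum_j p^{2j}T^j/j!$ is a $\BZ_p$-combination of $1,T,\dots,T^{d-1}$. This gives the bound at $p$.
\end{proof}

\begin{lem}\label{rho}
Let $A/F$ be an abelian variety such that $I_F$ acts trivially on $A[Np^2]$. Let $x\in X^+$ be such that $A_{\pi(x)}$ is isogenous to $A$. Then there is a continuous homomorphism $\rho:I_F\to\MT(x)(\BA_f)$ with small image such that
$$\sigma[x,1]=[x,\rho(\sigma)]\quad\text{in }\ \Sh(G,X)(\BC)=G(\BQ)\backslash X\times G(\BA_f).$$
\end{lem}
\begin{proof}
All endomorphisms of $A$ are defined over $F$ by \cite{Sil}, and hence so are all polarizations. Choose an isogeny $A\to A_{\pi(x)}$. It presents $[x,1]$ as the isogeny class of a triple $(A,\lambda,\eta)$, where $\lambda$ is defined over $F$ and $\eta:\BA_f^{2g}\simeq V_fA$. The formula holds with $\rho(\sigma)=\eta^{-1}\sigma\eta$.

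By Raynaud's criterion, $A$ is semistable. So for $\ell\neq p$, the group $I_F$ acts unipotently on $V_\ell A$ through its procyclic tame quotient. It acts trivially on $T_pA/p^2$. Thus $\Gamma=\rho(I_F)$ is small. By Deligne's theorem on Hodge cycles \cite{Del2}, an open subgroup of $\Gamma_\ell$ lies in $\MT(x)(\BQ_\ell)$. Taking logarithms, we see that all of $\Gamma_\ell$ does.
\end{proof}

\subsection{Weakly special subvarieties}\label{tools}
By a \emph{splitting} we mean a Shimura subdatum $(H,X_H)$ with generic Mumford--Tate group $H$, a component $X_H^+\subset X^+$, and a decomposition $H^\ad=H_1\times H_2$. It gives a decomposition $X_H^+=X_1\times X_2$. The weakly special subvarieties of the neutral component are the sets $\pi(X_1\times\{y\})$ with $y\in X_2$. Points come from the splitting with $H=G$ and $H_1=1$.

Let $Z$ be an irreducible closed subvariety of the neutral component. We use the following known results. Definable means definable in $\BR_{\an,\exp}$.
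\begin{itemize}
\item[(a)] The maximal weakly special subvarieties of $Z$ come from finitely many splittings (\cite{Ull}, \cite[Proposition 6.3]{DR}).
\item[(b)] The image of an irreducible algebraic subset of $X^+$ contained in $\pi^{-1}(Z)$ lies in a weakly special subvariety of $Z$ (the Ax--Lindemann theorem \cite{PT}).
\item[(c)] The uniformization of a connected Shimura variety is definable on a finite union of rational translates of a Siegel set \cite{KUY}.
\item[(d)] Let $\cF$ be such a finite union for a semisimple group $H_2\subset\GL_d$. If $q\in H_2(\BQ)$ has denominator at most $\Delta$ and $q\cF\cap\cF\neq\emptyset$, then the height of $q$ is $O(\Delta^d)$ \cite[Theorem 1.1]{Orr2}.
\item[(e)] Let $\{R_y\}$ be a definable family and $\epsilon>0$. The rational points of $R_y$ of height at most $T$ fall into $O(T^\epsilon)$ classes, uniformly in $y$, such that any two points of one class are joined by a semialgebraic path in $R_y$. (The classes are given by the blocks of \cite[Theorem 3.6]{Pil}.)
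\end{itemize}

For each of the finitely many splittings in (a), we make the following choices once and for all. Embed $H_2\subset\GL_d$ by the adjoint representation, and let $K_2=H_2(\BA_f)\cap K'$, with $K'$ as in Lemma \ref{denom}. Denote the projection $H\to H_2$ by a bar. Choose a compact open subgroup $K_H\subset K\cap H(\BA_f)$ with $\ol{K_H}\subset K_2$, and put $\Lambda=H(\BQ)_+\cap K_H$. The morphisms
\begin{equation}\label{diagram}
S\longleftarrow \Sh_{K_H}(H)\longrightarrow\Sh_{K_2}(H_2)
\end{equation}
and the component $\Lambda\backslash X_H^+$ of the middle term are defined over a number field \cite{Del1}. The connected components of the fibers of $\Lambda\backslash X_H^+\to \Sh_{K_2}(H_2)$ are the images of the sets $X_1\times\{y\}$.

Choose a fundamental set $\cF\subset X_2$ for $\ol\Lambda$ of the form in (c), and put
$$\cZ=\{y\in X_2:\pi(X_1\times\{y\})\subset Z\}.$$
This set is stable under $\ol\Lambda$. By analytic continuation, the condition can be tested on a small ball of $X_1$. So $\cZ\cap\cF$ is definable by (c), applied to $\Lambda\backslash X_H^+$.

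\subsection{Proof of Theorem \ref{descent}}
The group $G(\wh\BZ)$ acts on $S$, preserves Hecke orbits, and permutes the geometric components transitively. So we may assume that $Z$ is as in \ref{tools}. After an extension of $F$ of degree bounded in terms of $Z$, we may assume that $I_F$ acts trivially on $A[Np^2]$, and that $Z$, the diagrams \eqref{diagram} and the components $\Lambda\backslash X_H^+$ are defined over $F$.

Among the weakly special subvarieties of $Z$ that meet the Hecke orbit of $z$, choose one of maximal dimension, say $W$. Replace $z$ by a point of its Hecke orbit in $W$. For one of our splittings, we can write
$$W=\pi(X_1\times\{x_2\}),\qquad z=\pi(x),\qquad x=(x_1,x_2),\qquad x_2\in\cF.$$
Let $\rho$ be as in Lemma \ref{rho}, and let $\Gamma=\rho(I_F)\subset \MT(x)(\BA_f)\subset H(\BA_f)$. The map $\Sh(H,X_H)(\BC)\to\Sh(G,X)(\BC)$ is injective and $I_F$-equivariant. So the formula of Lemma \ref{rho} holds in $\Sh(H,X_H)$ as well.

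We first bound the action of $\Gamma$ transversally to $W$.

\begin{lem}\label{transversal}
The index $i=[\ol\Gamma:\ol\Gamma\cap K_2]$ is bounded in terms of $Z$.
\end{lem}
\begin{proof}
We have three steps.

First, we construct rational points. Let $\gamma=\rho(\sigma)$. The conjugate $[x,\gamma]$ of $[x,1]$ lies in the component $\Lambda\backslash X_H^+$. So there is $q_\gamma\in H(\BQ)_+$ with $q_\gamma\gamma\in K_H$, and then $\sigma z=\pi(q_\gamma x)$. Multiplying $q_\gamma$ on the left by an element of $\Lambda$, we arrange that $\ol q_\gamma x_2\in\cF$. Since $\sigma$ permutes the components of the fibers in \eqref{diagram}, we have $\sigma W=\pi(X_1\times\{\ol q_\gamma x_2\})$. As $\sigma W\subset Z$, the element $\ol q_\gamma$ belongs to the member $R_{x_2}$ of the definable family
$$R_y=\{q\in H_2(\BR)^+:qy\in\cZ\cap\cF\},\qquad y\in\cF.$$
Since $\ol q_\gamma\in K_2\ol\gamma^{-1}$, its denominator divides $d!\,i^d$ by Lemma \ref{denom}. By (d), its height is $O(i^{d^2})$.

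Second, we show that the points $\ol q_\gamma x_2$ take at least $i$ values. Suppose that $q=\ol q_{\gamma'}^{\,-1}\ol q_\gamma$ fixes $x_2$. Then $q$ centralizes $\MT(x_2)$, which is the image of $\MT(x)$. So it commutes with $\ol\Gamma$. From $\ol\gamma'^{-1}q\ol\gamma\in K_2$ we get
$$q\cdot\ol\gamma'^{-1}\ol\gamma\in K_2.$$
Thus $q$ is the product of an element of $K_2$ and an element of $\ol\Gamma$ that commute with each other. It follows that the powers of $q$ have bounded denominators, and that the eigenvalues of $q$ lie in $1+p^2\cO_\CP$. The stabilizer of $x_2$ in $H_2(\BR)$ is compact, so $q$ has finite order. Hence $q=1$, and $\ol\gamma'^{-1}\ol\gamma\in K_2$.

Third, apply (e) with $\epsilon=1/(2d^2)$. If $i$ is large, two elements $\ol q_\gamma$, $\ol q_{\gamma'}$ with $\ol q_\gamma x_2\neq\ol q_{\gamma'}x_2$ lie in one class. Then $\cZ$ contains a nonconstant semialgebraic path starting at $\ol q_\gamma x_2$. By curve selection, there is a nonconstant holomorphic algebraic map $c$ from a small disc $\Delta$ to $X_2$ with $c(0)=\ol q_\gamma x_2$ and $c(s)\in\cZ$ for small real $s\geq0$. By the identity theorem, $X_1\times c(\Delta)\subset\pi^{-1}(Z)$. Now (b) gives a weakly special subvariety of $Z$ that contains $\sigma z$ and has dimension larger than $\dim X_1=\dim W$. Since $\sigma z$ is in the Hecke orbit of $z$, this contradicts the choice of $W$.
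\end{proof}

Next we move $z$ along $W$. Let $H_1^{\mathrm{sc}}\to H$ be the natural map from the simply connected cover of $H_1$.

\begin{lem}\label{along}
There is $h\in H_1^{\mathrm{sc}}(\BA_f)$ such that $[\Gamma:\Gamma\cap hKh^{-1}]$ is bounded in terms of $Z$.
\end{lem}
\begin{proof}
The index is a product of local indices. For almost all $\ell$ we have $\Gamma_\ell\subset K_\ell$, and we take $h_\ell=1$. Let $i_\ell$ be the $\ell$-part of the index $i$ in Lemma \ref{transversal}.

Let $\ell\neq p$ be one of the remaining primes. Write a generator of $\Gamma_\ell$ as $u=\exp(n_1+n_2)$, with $n_j\in\Lie H_j\otimes\BQ_\ell$ nilpotent. Since $\ol u^{\,i_\ell}\in\GL_d(\BZ_\ell)$, the matrix $d!\,i_\ell\,\ad(n_2)$ is integral. The map $\ad$ is injective on $\Lie H_2$ and defined over $\BQ$. So there is an integer $C\geq1$, depending only on the splitting and not on $\ell$, such that $\exp(Ci_\ell n_2)\in K_\ell$. By the Jacobson--Morozov theorem, $n_1$ has arbitrarily small conjugates under $H_1^{\mathrm{sc}}(\BQ_\ell)$, and this group fixes $n_2$. So we can choose $h_\ell$ with $h_\ell^{-1}u^{Ci_\ell}h_\ell\in K_\ell$. The local index then divides the $\ell$-part of $Ci$. Hence the product of the local indices over $\ell\neq p$ is at most $Ci$.

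Now consider $p$. The map $H\to H^{\mathrm{ab}}\times H_1\times H_2$ is an isogeny, so it is proper on $\BQ_p$-points. The image of $\Gamma_p$ in $H^{\mathrm{ab}}(\BQ_p)$ lies in the maximal compact subgroup. Up to conjugation by $H_1^{\mathrm{sc}}(\BQ_p)$, the group $H_1(\BQ_p)$ has finitely many maximal compact subgroups. A subgroup of index $i_p$ in $\Gamma_p$ maps into $K_{2,p}$. Therefore some $h_p$ conjugates this subgroup into one of finitely many compact subgroups of $H(\BQ_p)$, which depend only on the splitting. Each of these meets $K_p$ in a subgroup of finite index.
\end{proof}

Let $z'\in S(\BC)$ be the image of $[x,h]$. It is in the Hecke orbit of $z$. By strong approximation for $H_1^{\mathrm{sc}}$, we have $z'=\pi(q^{-1}x)$ for some $q\in H_1^{\mathrm{sc}}(\BQ)$. So $z'\in W\subset Z$. Finally, $\sigma[x,h]=[x,\rho(\sigma)h]$, so $\sigma$ fixes $z'$ whenever $\rho(\sigma)\in hKh^{-1}$. Theorem \ref{descent} now follows from Lemma \ref{along}.\qed

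\section{Frobenii and periods}\label{secperiods}
Analytic spaces are Berkovich spaces. We use the branch of the $p$-adic logarithm with $\log p=0$. From now on we treat $\cH(Z)$ and $\cH^+(Z)$ together. In the first case, all isogenies preserve the polarizations up to a scalar, and $c_g=g(2g+1)$. In the second case, isogenies are arbitrary, and $c_g=4g^2-1$. We write $\cH(Z)$ in both cases.

\subsection{The logarithmic isocrystal}\label{logcrys}
Let $\ol\cS/\BZ_p$ be a smooth projective toroidal compactification of the integral model of $S$, with strict normal crossings boundary \cite{FC}. The bundle $H^1_{\mathrm{dR}}$ has a canonical extension $\cV$ to $\ol\cS$. It carries a logarithmic connection with nilpotent residues, a horizontal symplectic form, and the Hodge subbundle $\Fil$.

A \emph{chart} is an affine open $U\subset\ol\cS$ on which $\cV$ is trivialized, together with \'etale coordinates $t_j$ over $\BZ_p$ such that the boundary is $\{t_1\cdots t_r=0\}$. Here $r=0$ is allowed. Put $D=\{t_1=\dots=t_r=0\}\subset U$. Finitely many of the sets $D(\ol\BF_p)$ cover $\ol\cS(\ol\BF_p)$. Let $\wh U_\eta\subset U^\an$ and $\wh D_\eta\subset D^\an$ be the generic fibers of the $p$-adic completions. Let $\phi$ be the $\BZ_p$-linear lift of Frobenius with $\phi^*t_j=t_j^p$.

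For $\bar x\in D(\ol\BF_p)$, let $]\bar x[$ be its residue polydisc over $\Qb$. Let $\BD_{\bar x}$ be the space of horizontal sections of $\cV$ with coefficients in $\cO(]\bar x[)[\log t_1,\dots,\log t_r]$. On it we have the commuting operators $N_k=-\partial/\partial\log t_k$. Put $M_{\bar x}=\sum_kN_k\BD_{\bar x}$.

We recall the following facts from \cite[Chapters III, IV, VI]{FC} and from logarithmic Dieudonn\'e theory \cite[\S1]{Mad} (see also \cite{CI}).
\begin{itemize}
\item[(i)] The bundle $\cV$ with its connection underlies a convergent log $F$-isocrystal on $\ol\cS_{\BF_p}$. In a chart, its Frobenius is a horizontal isomorphism $\Phi:\phi^*\cV\simeq\cV$ on $\wh U_\eta$.
\item[(ii)] The space $\BD_{\bar x}$ has dimension $2g$ over $\Qb$, and $\Phi$ induces a semilinear Frobenius $\varphi$ on it. Let $x\in S(\Qa)$ reduce to $\bar x$. Then evaluation at $x$ identifies $(\BD_{\bar x},\varphi)$ with the semistable Dieudonn\'e module of $A_x$ inside $H^1_{\mathrm{dR}}(A_x)$. Its monodromy operator is a nonzero multiple of $\sum_kv(t_k(x))N_k$.
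\item[(iii)] The space $M_{\bar x}$ is isotropic. The $N_k$ are linearly independent elements of $\mathrm{Sym}^2M_{\bar x}\subset\mathfrak{sp}(\BD_{\bar x})$, and every combination of them with positive rational coefficients has image $M_{\bar x}$. (They are the generators of a cone whose interior consists of positive definite forms.)
\end{itemize}
The semistable Dieudonn\'e module is functorial in the abelian variety. This does not depend on the branch of the logarithm, since a change of branch acts by an exponential of the monodromy operator. So for an isogeny $\alpha:A_x\to A_z$ with $x,z\in S(\Qa)$, pullback on de Rham cohomology satisfies
\begin{equation}\label{functorial}
\alpha^*\BD_{\bar z}=\BD_{\bar x},\qquad\alpha^*\varphi=\varphi\alpha^*,\qquad\alpha^*M_{\bar z}=M_{\bar x}.
\end{equation}

\subsection{Overconvergence}\label{overconv}
Fix a chart. For a point $a$ of $D^\an$, let $N_k(a)$ be the residues of the connection on the fiber $\cV_a$. The horizontal sections near $a$ are
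\begin{equation}\label{solution}
z\longmapsto P(a,z)\exp\Big(-\sum_k\log t_k(z)\,N_k(a)\Big)v,\qquad v\in\cV_a,
\end{equation}
for a unique power series $P(a,z):\cV_a\to\cV_z$ in $t(z)-t(a)$ with $P(a,a)=1$. If $a$ is a $\CP$-point that reduces to $\bar x$, we use \eqref{solution} to identify $\cV_a$ with $\BD_{\bar x}\otimes\CP$. Then $N_k(a)$ becomes $N_k$.

For $\varrho<1$, let $\cK_\varrho\subset\wh D_\eta\times\wh U_\eta$ be the set of points $(a,z)$ that reduce to the diagonal and satisfy $|t_j(z)-t_j(a)|\leq\varrho$ for all $j$. It is the product of $\wh D_\eta$ with a closed polydisc, so it is compact. Write
$$\Phi_i(z)=\Phi(z)\Phi(\phi z)\cdots\Phi(\phi^{i-1}z):\cV_{\phi^iz}\to\cV_z.$$
Comparing residues, we have
\begin{equation}\label{Nphi}
N_k(a)\Phi_i(a)=p^i\,\Phi_i(a)N_k(\phi^ia).
\end{equation}

\begin{lem}\label{open}
The maps $\phi$ and $\Phi$ extend to an open neighborhood of $\wh U_\eta$ in $U^\an$. For every $\varrho<1$, the function $P$ extends analytically to an open neighborhood of $\cK_\varrho$ in $(D\times U)^\an$, with invertible values.
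\end{lem}
\begin{proof}
Since the coordinates are \'etale, $\phi$ is defined on the weak completion of $U$, and so on a neighborhood of $\wh U_\eta$.

By (i), the Frobenius of $\cV$ is an isomorphism between the two pullbacks of $\cV$ to the logarithmic tube of the graph of Frobenius. This tube is taken in a logarithmic blow-up of $\ol\cS\times\ol\cS$, on which $t_k'/t_k^p$ is a unit along the graph. The blow-up is proper, and the graph is closed in its special fiber because $\ol\cS$ is proper. So the tube is open in the analytification of the blow-up. The map $(\mathrm{id},\phi)$ sends $\wh U_\eta$ into the tube, and hence also a neighborhood of $\wh U_\eta$. This extends $\Phi$.

As the residues are nilpotent, the recursion for the coefficients of $P$ shows that they grow at most exponentially, uniformly on each affinoid of $D^\an$. So $P$ is analytic and invertible on a neighborhood of the diagonal copy of $D^\an$. This neighborhood contains $\cK_{\varrho_0}$ for some $\varrho_0>0$. By the horizontality of $\Phi$, \eqref{Nphi} and the uniqueness of $P$,
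\begin{equation}\label{dwork}
P(a,z)=\Phi_i(z)\,P(\phi^ia,\phi^iz)\,\Phi_i(a)^{-1}.
\end{equation}
The map $\phi\times\phi$ sends $\cK_\varrho$ into $\cK_{\varrho'}$ with $\varrho'=\max(\varrho^p,|p|\varrho)$. So for large $i$, the right hand side of \eqref{dwork} is analytic on a neighborhood of $\cK_\varrho$.
\end{proof}

\subsection{Periods of conjugates}
Let $\tau$ be an element of the Weil group of $\BQ_p$ that induces the $p^i$-th power map on $\ol\BF_p$, with $i\geq0$. It acts on $\CP$ and preserves $\Qa$. It gives a semilinear bijection $\BD_{\bar x}\to\BD_{\tau\bar x}$. Hence
$$\theta_\tau=\varphi^i\circ\tau^{-1}:\BD_{\tau\bar x}\longrightarrow\BD_{\bar x}$$
is linear. We extend it $\CP$-linearly. It sends a section $s$ to $\Phi_i\cdot(s\circ\phi^i)$. By \eqref{Nphi} and \eqref{dwork}, the identifications of \ref{overconv} turn $\theta_\tau$ into $\Phi_i(a):\cV_{\phi^ia}\to\cV_a$.

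For a point $x'\in S(\CP)$ that reduces to $\tau\bar x$, regard $\Fil_{x'}$ as a subspace of $\BD_{\tau\bar x}\otimes\CP$ by evaluation at $x'$. Define
$$\per_\tau(x')=\theta_\tau(\Fil_{x'})\subset\BD_{\bar x}\otimes\CP.$$
Near each point, $\per_\tau$ is an analytic map to a Grassmannian. It is an immersion by the Kodaira--Spencer isomorphism. Let $a$ be any $\CP$-point of $D$ that reduces to $\bar x$. Then \eqref{solution} and \eqref{Nphi} give, inside $\cV_a$,
\begin{equation}\label{performula}
\per_\tau(x')=\exp\Big(p^{-i}\sum_k\log t_k(x')\,N_k(a)\Big)\,\Phi_i(a)\,P(\phi^ia,x')^{-1}\,\Fil_{x'}.
\end{equation}

Now let $f:Y\to S_\CP$ be a morphism, $Z\subset S_\CP$ a closed subvariety, and $m=m(Y,Z)$. Denote their conjugates by $f^\tau,Y^\tau,Z^\tau$.

\begin{lem}\label{germ}
Let $y\in Y(\CP)$ and $z\in Z(\CP)$ be such that $f(y),z\in S(\Qa)$, and let $\alpha:A_{f(y)}\to A_z$ be an isogeny. Then the analytic locus
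$$\{(y',z')\in Y^\tau\times Z^\tau:\ \alpha^*\per_\tau(z')=\per_\tau(f^\tau(y'))\}$$
contains $(\tau y,\tau z)$, and has dimension at most $m$ at this point.
\end{lem}
\begin{proof}
By \eqref{functorial}, $\alpha^*\theta_\tau=\theta_\tau(\tau\alpha)^*$. So the locus is the set where the parallel transport of $(\tau\alpha)^*$ respects the Hodge filtrations. In particular it contains $(\tau y,\tau z)$.

In characteristic $0$, this is the condition for $\tau\alpha$ to deform. So the completion of the locus equals the completion at $\tau\alpha$ of the scheme of isogenies over $Y^\tau\times Z^\tau$. Since $\per_\tau$ is an immersion, this scheme is unramified over $Y^\tau$ near $\tau\alpha$. The image in $Y^\tau$ of a Zariski neighborhood of $\tau\alpha$ is constructible, and $f^\tau$ maps it into $\cH(Z^\tau)$. So its dimension is at most $m(Y^\tau,Z^\tau)=m$.
\end{proof}

\section{Counting residue classes}\label{seccount}

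\subsection{A counting lemma}
\begin{lem}\label{count}
Let $\cW$ be a closed analytic subspace of an open subset of the analytification of a $\CP$-variety, and let $\psi:\cW\to\BA^{s,\an}$ be a morphism. Let $\Omega\subset\cW(\CP)$ be relatively compact in $\cW$, and assume that $\dim_\omega\cW\leq\delta$ for all $\omega\in\Omega$. Let $\Xi$ be the closure of $\psi(\Omega)$ in $\CP^{\!s}$. Then the image of $\Xi\cap\BZ_p^s$ in $(\BZ/p^b)^s$ has $O(p^{b\delta})$ elements.
\end{lem}
\begin{proof}
We are free to split $\Omega$ into finitely many parts. The space $\cW$ has no boundary. So we may assume that $\Omega$ lies in a compact subset of the interior of a strictly affinoid domain $V$, in the sense of \cite[\S2.5]{Ber}. Passing to irreducible components, we may assume that $V$ is reduced, of dimension $\delta'\leq\delta$.

Choose a Noether normalization $R=\CP\langle T_1,\dots,T_{\delta'}\rangle\subset\cO(V)$. It maps the interior of $V$ to the interior of the closed unit polydisc, which is the disjoint union of the open residue polydiscs. After another splitting and a translation, we have $|T_j|\leq\varrho<1$ on $\Omega$ for all $j$.

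Let $\|\cdot\|$ be the supremum norm. By the open mapping theorem, there are $e_1,\dots,e_l\in\cO(V)$ such that every $h\in\cO(V)$ can be written as $\sum_j h_je_j$ with $h_j\in R$ and $\|h_j\|\leq\|h\|$. Choose $\beta\geq0$ such that the $e_j$ and the coordinates of $\psi$ have norm at most $p^\beta$.

Let $x_1,\dots,x_J\in\Xi\cap\BZ_p^s$ be pairwise incongruent modulo $p^b$. Put
$$Q_u(X)=\prod_{j=1}^s\binom{X_j-x_{u,j}-1}{p^b-1},\qquad 1\leq u\leq J.$$
By Lucas's congruence, the matrix $(Q_u(x_v))$ is congruent to the identity modulo $p$. Choose $\omega_v\in\Omega$ with $\psi(\omega_v)$ so close to $x_v$ that the same holds for the matrix $\big(Q_u(\psi(\omega_v))\big)$.

We have $\|Q_u\circ\psi\|\leq p^{s(\beta+1)p^b}$. Choose an integer $B=O(p^b)$ such that
$$\varrho^B\,p^{s(\beta+1)p^b+\beta}<1.$$
Write $Q_u\circ\psi=\sum_j h_{uj}e_j$ as above, and delete from each $h_{uj}$ the monomials of degree at least $B$. This changes the values on $\Omega$ by elements of absolute value less than $1$. So the matrix of values at the $\omega_v$ stays invertible, and the $J$ truncated functions are linearly independent. They lie in a space of dimension at most $lB^{\delta'}$. Hence $J=O(p^{b\delta})$.
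\end{proof}

\subsection{The space of isogenies}
Let $S_{\leq e}\subset S(\Qa)$ be the set of points of degree at most $e$ over $\Qb$. Theorems \ref{main} and \ref{dimthm} will both follow from the next statement.

\begin{thm}\label{technical}
Let $f:Y\to S_\CP$ be a morphism, $Z\subset S_\CP$ a closed subvariety, and $m=m(Y,Z)$. Let $\iota$ be an open immersion into $Y^\an$ of a $d$-dimensional open polydisc of radius larger than $1$. For $e\geq1$, let $\Sigma_e$ be the closure in $\CP^{\!d}$ of
$$\{y\in\cO_\CP^d:\ f\iota(y)\in S_{\leq e}\cap\cH(Z)\}.$$
Let $L/\BQ_p$ have degree $n<\infty$. Then the image of $\Sigma_e\cap\cO_L^d$ in $(\cO_L/p^b)^d$ has $O(p^{b(nm+c_g)})$ elements.
\end{thm}

\begin{proof}
We have four steps.

First, we make some reductions. Cut $\cO_L^d$ into finitely many small balls and rescale them. Then we may assume that the image of $f\iota$ lies in one residue polydisc $]\bar x[$, and that the logarithms of the boundary coordinates at $\bar x$ are analytic on the source of $\iota$. Choose elements $\tau_1=1,\tau_2,\dots,\tau_n$ of the Weil group that restrict to the $n$ embeddings of $L$, with $\tau_\nu$ inducing the $p^{i_\nu}$-th power map, $i_\nu\geq0$. Put $\BD=\BD_{\bar x}\otimes\CP$ and $M=M_{\bar x}\otimes\CP$. The maps
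$$\Psi_\nu=\per_{\tau_\nu}\circ(f\iota)^{\tau_\nu}$$
are analytic maps from the open polydisc to the Grassmannian of $\BD$.

Let $y\in\cO_\CP^d$ satisfy $f\iota(y)\in S_{\leq e}\cap\cH(Z)$. Every point of $S$ isogenous to $f\iota(y)$ is defined over $\Qa$. Apply Theorem \ref{descent} to the Zariski closure of $Z(\CP)\cap S(\Qa)$. We obtain an integer $e'$, independent of $y$, a point $z\in Z(\CP)\cap S_{\leq e'}$, and an isogeny $\alpha:A_{f\iota(y)}\to A_z$. We split the set of such $y$ into finitely many parts, and assume that the reduction $\bar z$ always lies in $D(\ol\BF_p)$ for one chart $U$. Put $E=e'!$ and $\varrho=|p|^{1/E}$.

Second, we define an analytic space. Consider tuples
$$\omega=\big(a,\ (z_\nu),\ (c_k),\ (w_{\nu k}),\ j,\ (y_\nu)\big),\qquad1\leq\nu\leq n,\quad 1\leq k\leq r,$$
in the analytification of
$$D\times U^n\times\BA^r\times\BA^{nr}\times\BP\big(\Hom(\CP^{\!2g},\BD)\big)\times(\BA^d)^n$$
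over $\CP$. Since $\cV$ is trivialized on $U$, we regard $j$ as a nonzero map $\cV_a\to\BD$ up to a scalar. The conditions
\begin{equation}\label{compact}
a\in\wh D_\eta,\quad(\phi^{i_\nu}a,z_\nu)\in\cK_\varrho,\quad|c_k|\leq1,\quad|w_{\nu k}-1|\leq\varrho,\quad|y_\nu|\leq1
\end{equation}
define a compact set. By Lemma \ref{open}, it has an open neighborhood $\cA$ on which the subspaces $\Psi_\nu(y_\nu)\subset\BD$ and
$$\Pi_\nu(\omega)=\exp\Big(\sum_k\frac{\log w_{\nu k}}{Ep^{i_\nu}}N_k(a)\Big)\,\Phi_{i_\nu}(a)\,P(\phi^{i_\nu}a,z_\nu)^{-1}\,\Fil_{z_\nu}\subset\cV_a$$
vary analytically. Let $\cW\subset\cA$ be the closed analytic subspace defined by the following conditions:
\begin{itemize}
\item[(1)] $z_\nu$ lies in the Zariski closure of $Z^{\tau_\nu}$, and $t_l(a)=t_l(z_1)$ for $l>r$;
\item[(2)] $w_{\nu k}\,t_k(z_1)^{Ep^{i_\nu}}=c_k^{\,p^{i_\nu}-1}\,t_k(z_\nu)^E$;
\item[(3)] $jN_k(a)\cV_a\subset M$, and, in the polarized case, the pullback by $j$ of the symplectic form of $\BD$ is a multiple of that of $\cV_a$;
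\item[(4)] $j\,\Pi_\nu(\omega)\subset\Psi_\nu(y_\nu)$.
\end{itemize}
The variables $c_k,w_{\nu k}$ serve to keep the logarithms analytic as $z_\nu$ approaches the boundary. They are absent in the case of good reduction.

Suppose that $\omega$ is a $\CP$-point satisfying (2), that $a$ reduces to $\bar z$ and $z_\nu$ to $\tau_\nu\bar z$, and that all $t_k(z_\nu)$ and $c_k$ are nonzero. Taking logarithms in (2) and using \eqref{performula}, we get, inside $\cV_a=\BD_{\bar z}\otimes\CP$,
\begin{equation}\label{Pi}
\Pi_\nu(\omega)=\exp\Big(\sum_k\Big(\frac{1-p^{-i_\nu}}{E}\log c_k-\log t_k(z_1)\Big)N_k\Big)\,\per_{\tau_\nu}(z_\nu).
\end{equation}

Third, we attach a point of $\cW$ to each triple $(y,z,\alpha)$ from the first step. Put $y_\nu=\tau_\nu y$ and $z_\nu=\tau_\nu z$. Let $a$ be the point of $D$ in $]\bar z[$ with $t_l(a)=t_l(z)$ for $l>r$. Let $c_k$ be the power of $p$ for which $u_k=t_k(z)^E/c_k$ is a unit, and put $w_{\nu k}=\tau_\nu(u_k)/u_k^{p^{i_\nu}}$. Finally, put
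$$j=\alpha^*\circ\exp\Big(\sum_k\log t_k(z)N_k\Big).$$
An integral element of degree at most $e'$ over $\Qb$ is within distance $\varrho$ of the Teichm\"uller lift of its reduction. This gives \eqref{compact}. Conditions (1) and (2) hold by construction, and (3) follows from \eqref{functorial}. Since $\log c_k=0$, condition (4) follows from \eqref{Pi} and Lemma \ref{germ}. Let $\Omega\subset\cW(\CP)$ be the set of points so obtained. It is relatively compact.

Claim: $\dim_{\omega_0}\cW\leq nm+c_g$ for every $\omega_0\in\Omega$.

Let $\omega_0$ come from $(y,z,\alpha)$. On a small neighborhood of $\omega_0$ in $\cW$, the map $j$ is invertible, formula \eqref{Pi} holds, and $a$ and the $w_{\nu k}$ are functions of the other coordinates. On this neighborhood consider the analytic map
\begin{equation}\label{fibration}
\omega\longmapsto\big(j^\natural,(c_k)\big),\qquad j^\natural=j\circ\exp\Big(-\sum_k\log t_k(z_1)N_k\Big):\BD_{\bar z}\otimes\CP\to\BD.
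\end{equation}
The isomorphisms $\BD_{\bar z}\otimes\CP\to\BD$ up to a scalar, taken to be similitudes in the polarized case, form a variety of dimension $c_g$. By (3) and \eqref{functorial}, $j^\natural$ lies in the subvariety of those that carry $M_{\bar z}\otimes\CP$ onto $M$. Let $\mu=\dim M\leq g$. The codimension of this subvariety is $2\mu(g-\mu)+\mu(\mu+1)/2$ in the polarized case, and $\mu(2g-\mu)$ in the other case. Both numbers are at least $\mu(\mu+1)/2$, and $\mu(\mu+1)/2\geq r$ by \ref{logcrys} (iii). So the target of \eqref{fibration} has dimension at most $(c_g-r)+r=c_g$.

On the fiber of \eqref{fibration} through $\omega_0$, we have $j^\natural=\alpha^*$ and $\log c_k=0$. By \eqref{Pi}, condition (4) becomes $\alpha^*\per_{\tau_\nu}(z_\nu)=\Psi_\nu(y_\nu)$ for all $\nu$. So the fiber embeds in the product of $n$ loci as in Lemma \ref{germ}, and has dimension at most $nm$ at $\omega_0$. The claim follows.

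Finally, choose a $\BZ_p$-basis of $\cO_L^d$. The embeddings $\tau_\nu$ give a linear isomorphism
$$\CP^{\!nd}=\cO_L^d\otimes_{\BZ_p}\CP\simeq(\CP^{\!d})^n.$$
Let $\psi(\omega)\in\BA^{nd}$ be the image of $(y_\nu)_\nu$ under its inverse. The $\tau_\nu$ are continuous. So the closure of $\psi(\Omega)$ contains every point of $\cO_L^d=\BZ_p^{nd}$ that is a limit of the points $y$ under consideration. The theorem now follows from Lemma \ref{count}.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{dimthm}}
Let $d=\dim Y$, and let $e$ be the ramification index of $F$ over $\BQ_p$. Then $S(F)\subset S_{\leq e}$. The sets $\iota(\cO_F^d)$, for $\iota$ as in Theorem \ref{technical} and defined over $F$, form a basis of the topology of $Y(F)$.

\begin{proof}[Proof of Theorem \ref{dimthm}]
Cover the compact set by finitely many $\iota(\cO_F^d)$, and apply Theorem \ref{technical} with $L=F$. The assertion about the measure follows because $(\cO_F/p^b)^d$ has $p^{bnd}$ elements.
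\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set $f^{-1}\cH(Z)$ is a countable union of closed subvarieties of $Y_\CP$, all of them proper by hypothesis. If $d=0$, it is empty. Otherwise $m\leq d-1$, since $\CP$ is uncountable.

If $[F:\BQ_p]$ is infinite, then so is the residue field of $F$. So in every case $F$ contains a finite extension $L/\BQ_p$ of degree $n>c_g$. Suppose that $Y(F)\cap f^{-1}\cH(Z)$ is dense in some $\iota(\cO_F^d)$. Then $\Sigma_e\supset\cO_L^d$. Theorem \ref{technical} gives $nd\leq n(d-1)+c_g$, which contradicts $n>c_g$.
\end{proof}

\section{Small degree}\label{secsharp}

\subsection{A superspecial residue polydisc}
Let $N=p+1$, and let $E_0/\BF_{p^2}$ be a supersingular elliptic curve with Frobenius $-p$. Its $N$-torsion and its endomorphisms are defined over $\BF_{p^2}$. So $E_0^g$, with the product polarization, gives an $\BF_{p^2}$-point of the moduli space. Let $\mathcal B$ be its residue polydisc over $\BQ_{p^2}$.

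Let $I/\BQ$ be the group of self-quasi-isogenies of $E_0^g$ that preserve the polarization. It is a form of $\Sp_{2g}$. The automorphism group $J$ of the polarized $p$-divisible group is a compact open subgroup of $I(\BQ_p)$. By the Serre--Tate theorem, $J$ acts continuously on $\mathcal B(F)$, and the subgroup $J\cap I(\BQ)$ preserves Hecke orbits. This subgroup is dense in $J$ by weak approximation.

Let $\Fl$ be the Lagrangian Grassmannian of the isocrystal of $E_0^g$. The period map $\per:\mathcal B\to\Fl^\an$ is \'etale and $J$-equivariant \cite[Chapter 5]{RZ}.

\subsection{Proof of Theorem \ref{sharp}}
Let $n=[F:\BQ_p]$ and $\mathfrak j=\Lie J$. A cotangent vector $\xi\in T^*\Fl(F)$, composed with the infinitesimal action at its base point, gives a $\BQ_p$-linear map $\mu_\xi:\mathfrak j\to F$. This map is surjective if and only if the $n$ functionals $\tau\circ\mu_\xi$, for $\tau:F\to\ol\BQ_p$, are linearly independent. This is a Zariski open condition on the smooth geometrically irreducible variety $R=\Res_{F/\BQ_p}T^*\Fl_F$.

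We check that the open set is nonempty. Over $\ol\BQ_p$, the variety $R$ is a product of $n$ copies of $T^*\Fl$, and the $n$ functionals are the values of the moment map on the factors. The image of the moment map spans a nonzero subrepresentation of the coadjoint representation of $\Sp_{2g}$, hence all of it. Since $n\leq\dim\Sp_{2g}$, we can choose $n$ linearly independent values.

The points of $R(\BQ_p)$ lying over $\per(\mathcal B(F))$ form a nonempty open set, which is therefore Zariski dense in $R$. So there are $z\in\mathcal B(F)$ and a cotangent vector $\xi$ at $\per(z)$ such that $\mu_\xi$ is surjective. Choose a hypersurface $Z\subset S_F$ that is smooth at $z$, with tangent space $\ker(\per^*\xi)$. Then the map
$$J\times\big(Z(F)\cap\mathcal B(F)\big)\longrightarrow\Fl(F),\qquad(\gamma,z')\longmapsto\gamma\,\per(z')$$
is a submersion of $\BQ_p$-manifolds at $(1,z)$. As $\per$ is a local isomorphism, $J\cdot(Z(F)\cap\mathcal B(F))$ contains a neighborhood of $z$ in $S(F)$. The subset $(J\cap I(\BQ))\cdot(Z(F)\cap\mathcal B(F))$ of $\cH(Z)$ is dense in this neighborhood.\qed

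\end{document}
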